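\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ta}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vr}{\varrho}
\newcommand{\vps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Exact relaxation rate for soft potential]{The exact relaxation rate for the Boltzmann equation with soft potential and specular reflection}
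\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A specular wall does not slow down fast particles, and for soft potentials these particles rarely collide. We determine the resulting relaxation rate for the cutoff Boltzmann equation in a bounded domain, for all exponents $-3<\vr<0$. If $F=\mu+\sqrt\mu f$ and $e^{q|v|^\ta/4}f_0$ is bounded and small, we prove $\|f(t)\|_\infty\le C\exp(-\la_*t^{\ta/(\ta-\vr)})$ with an explicit $\la_*$, and the reverse inequality for an open dense set of data. This answers a question of Liu and Yang. For $\ta<2$, smallness is needed only in $L^1$, and to leading order the solution consists of the particles that have never collided. For $\ta=2$, large amplitudes can destroy the weighted bound. Corresponding sharp results hold for stretched exponential tails and for polynomial tails of every order that ensures finite energy. The domain may be strictly convex and $C^3$, or smooth with no tangent line of infinite order. In particular it may be any analytic domain, convex or not.
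\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and background}
The return of a rarefied gas to equilibrium depends on both the intermolecular force and the wall of the container. We study the Boltzmann equation
\begin{equation}\label{be}
\pa_tF+v\cdot\na_xF=Q(F,F),\qquad F(0)=F_0,\qquad (x,v)\in\Om\times\R^3,
\end{equation}
with the specular reflection condition
\begin{equation}\label{sbd}
F(t,x,v)=F\big(t,x,v-2(v\cdot n(x))n(x)\big),\qquad x\in\pa\Om,
\end{equation}
where $n$ is the outward unit normal. The collision operator is
\begin{gather*}
Q(F_1,F_2)=Q^+(F_1,F_2)-\nu[F_1]F_2,\\
Q^+(F_1,F_2)=\iint B\,F_1(u')F_2(v')\,d\omega du,\qquad \nu[F]=\iint B\,F(u)\,d\omega du,
\end{gather*}
with $v'=v+[(u-v)\cdot\omega]\omega$, $u'=u+v-v'$ and $\omega\in\S^2$. We consider soft potentials with Grad's cutoff:
\begin{equation}\label{soft}
B=|u-v|^\vr b_0(\phi),\qquad -3<\vr<0,\qquad 0<b_0(\phi)\le C\cos\phi,
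\end{equation}
where $\cos\phi=|\omega\cdot(u-v)|/|u-v|$ and $0\le\phi<\pi/2$. For $\mu=(2\pi)^{-1}e^{-|v|^2/2}$, the collision frequency $\nu=\nu[\mu]\sim\jb v^\vr$ is radial, and Taylor's formula gives
\begin{equation}\label{nu}
\nu(v)=\nu_0|v|^\vr\big(1+O(|v|^{-2})\big)\ \text{ as }|v|\to\infty,\qquad \nu_0=\sqrt{2\pi}\int_{\S^2}b_0\,d\omega .
\end{equation}

Caflisch \cite{Caf} found that balancing $e^{-\nu t}$ against an exponential velocity weight produces stretched exponential decay. On the torus, Strain and Guo \cite{SG} proved decay $e^{-\la t^{\rho_0}}$, $\rho_0=\ta/(\ta-\vr)$, for weights $e^{q|v|^\ta/4}$ and some $\la>0$.

In bounded domains, the $L^2$--$L^\infty$ method of Guo \cite{Guo10} treats specular reflection for hard potentials when $\Om$ is analytic and strictly convex. It was extended to $C^3$ strictly convex domains \cite{KL1}, and to certain non-convex cylindrical and toroidal domains \cite{KL2,KKL}.

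The closest work to ours is that of Liu and Yang \cite{LY} on soft potentials. For diffuse reflection they obtain the exponent $\rho_0$. For specular reflection they assume that $\Om$ is analytic and strictly convex and that the data are small in weighted $L^\infty$. They obtain decay $e^{-\la t^{\rho_1}}$ with $\rho_1=(\ta+\vartheta\vr)/(\ta-\vr)<\rho_0$, where $0<\vartheta<-\ta/\vr$, and they ask whether $\rho_0$ can be reached. Later improvements for diffuse reflection \cite{DHWZ} and for inflow \cite{DD} use the fact that the wall quickly thermalizes or absorbs fast particles. A specular wall does neither.

Data of large amplitude were treated in \cite{DW,DHWZ} for diffuse reflection, in \cite{DKL} for specular reflection with hard potentials, and in \cite{KLP,KK} for soft potentials on the torus. For polynomial tails see \cite{GMM}, and \cite{Cao} for cutoff soft potentials without boundary. Lower bounds on the rate were studied in \cite{CCL} for the homogeneous equation and in \cite{CHJ} without cutoff. To our knowledge, the sharp constant in the exponent has not been determined for the nonlinear cutoff equation, even on the torus.

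\subsection{Domain, Characteristics and Perturbation}
Let $\Om=\{\xi<0\}$ be bounded and connected, with $\xi\in C^2$ and $\na\xi\ne0$ on $\pa\Om=\{\xi=0\}$. Take $x\in\overline\Om$ and $e\in\S^2$, with $e$ not tangent if $x\in\pa\Om$. The \emph{ray} $Y(\ell;x,e)$ leaves $x$ in the direction $e$ with unit speed. When it arrives at $y\in\pa\Om$ with direction $e'$, the contact is of one of three kinds:
\begin{itemize}
\item \emph{transversal}, if $\na\xi(y)\cdot e'\neq0$; the ray is then reflected;
\item \emph{diffractive}, if $\na\xi(y)\cdot e'=0$ and $\na^2\xi(y)(e',e')<0$; the ray then goes straight on;
\item \emph{degenerate}, if $\na\xi(y)\cdot e'=\na^2\xi(y)(e',e')=0$; the ray is then stopped.
\end{itemize}
A ray is \emph{tame} if it has no degenerate contact, and \emph{regular} if all its contacts are transversal. Our geometric assumption is
\begin{equation}\label{G}\tag{G}
\text{no ray has infinitely many contacts within a finite length.}
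\end{equation}
By Lemma \ref{geo}, \eqref{G} holds for strictly convex $C^3$ domains. It also holds for $C^\infty$ domains of \emph{finite type}, meaning that no line has contact of infinite order with $\pa\Om$. Every bounded analytic domain is of finite type, since its boundary cannot contain a line.

Under \eqref{G} almost every ray is regular, as shown in Section \ref{cyc}. The billiard flow $\Phi_t=(X_t,V_t)$ is thus defined almost everywhere, and it preserves $|v|$ and Lebesgue measure. We write $\CT h=H$ if
\[
h(t,\Phi_tz)=h(0,z)+\int_0^tH(s,\Phi_sz)\,ds\quad\text{for a.e. }z=(x,v).
\]
A \emph{solution} of \eqref{be}, \eqref{sbd} is a function $F$ such that $\CT F=Q(F,F)$ and $\jb v^4F$ is bounded on bounded time intervals. The perturbation $g=F-\mu$ satisfies
\begin{equation}\label{BE}
\CT g+\nu g=Kg+Q(g,g),
\end{equation}
where $Kg=K_2g-\mu\nu[g]$ and $K_2g=Q^+(\mu,g)+Q^+(g,\mu)$. We also put $\overline Kg=K_2g+\mu\nu[g]$, so that $|Kg|\le\overline K|g|$.

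Let $\CN$ be spanned by $1$, $|v|^2$ and the functions $b(x)\cdot v$, where $b(x)=\varpi\times x+b_1$ is a rigid field tangent to $\pa\Om$. Such a field $b\neq0$ exists only if $\Om$ has an axis of symmetry. Define $\Pi g\in\CN\mu$ by $\iint(g-\Pi g)\zeta\,dxdv=0$ for all $\zeta\in\CN$. The usual normalization of mass, energy and angular momentum is
\begin{equation}\label{cons}
\Pi(F_0-\mu)=0 .
\end{equation}

\subsection{Main results}
For $q>0$ and $0<\ta\le2$ set
\begin{equation}\label{lam}
w_{q,\ta}=e^{q|v|^\ta/4},\qquad\rho_0=\frac\ta{\ta-\vr},\qquad
\la_*=\Big(\frac{\nu_0}{\rho_0}\Big)^{\rho_0}\Big(\frac{q}{4(1-\rho_0)}\Big)^{1-\rho_0}.
\end{equation}
Then $\la_*t^{\rho_0}=\min_{r>0}(\nu_0r^\vr t+qr^\ta/4)$. The minimum is attained at a point $r_t$ proportional to $t^{1/(\ta-\vr)}$.

\begin{theorem}\label{th1}
Assume \eqref{soft} and \eqref{G}. Let $w=w_{q,\ta}$, with $q<1$ if $\ta=2$. There is $M_0\in(0,\infty]$, with $M_0=\infty$ if $\ta<2$, such that for each $M\in(0,M_0)$ there are $\vps,C>0$ with the following properties. Let $F_0=\mu+\sqrt\mu f_0\ge0$ satisfy \eqref{cons} and
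\begin{equation}\label{data}
\|wf_0\|_\infty\le M,\qquad\|F_0-\mu\|_1\le\vps .
\end{equation}
\begin{enumerate}
\item[(i)] The problem \eqref{be}, \eqref{sbd} has a unique global solution $F=\mu+\sqrt\mu f\ge0$, and
\[
\|wf(t)\|_\infty\le C\|wf_0\|_\infty,\qquad\|f(t)\|_\infty\le Ce^{-\la_*t^{\rho_0}}\|wf_0\|_\infty .
\]
\item[(ii)] Suppose that
\begin{equation}\label{tail}
\liminf_{r\to\infty}\|wf_0\mathbf 1_{r\le|v|\le r+1}\|_\infty>0 .
\end{equation}
Then $\|f(t)\|_\infty\ge ce^{-\la_*t^{\rho_0}}$ for some $c>0$ and all large $t$. Among the data above, those satisfying \eqref{tail} are open and dense for the norm $\|w\,\cdot\,\|_\infty$.
\item[(iii)] If $\ta<2$, then $\|f(t)-e^{-\nu t}f_0\circ\Phi_{-t}\|_\infty=o(e^{-\la_*t^{\rho_0}})$ as $t\to\infty$.
\end{enumerate}
Finally, the restriction on $M$ for $\ta=2$ is necessary:
\begin{enumerate}
\item[(iv)] If $\ta=2$ and $M$ is large, then for every $\vps>0$ there is $F_0\ge0$ satisfying \eqref{cons} and \eqref{data} whose solution is global and has $\sup_t\|wf(t)\|_\infty=\infty$.
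\end{enumerate}
\end{theorem}

The factor $\sqrt\mu$ imposes a Gaussian tail, which is not needed. Consider a base weight $m$ of order $\beta$:
\begin{equation}\label{m}
\begin{aligned}
&m=\jb v^k,&&k>5,\quad\beta=0,\qquad\text{or}\\
&m=e^{a\jb v^\beta},&&a>0,\quad0<\beta\le2,\quad a<\tfrac12\text{ if }\beta=2.
\end{aligned}
\end{equation}
Consider also an additional weight $w$ of order $\ta\le\beta$, with its rate $D$:
\begin{equation}\label{w}
\begin{aligned}
&w=\jb v^p,&&D(t)=(1+t)^{-p/|\vr|},&&p>0,\quad\ta=0,\qquad\text{or}\\
&w=w_{q,\ta},&&D(t)=e^{-\la_*t^{\rho_0}},&&\ta>0,\quad a+\tfrac q4<\tfrac12\text{ if }\ta=2.
\end{aligned}
\end{equation}

\begin{theorem}\label{th2}
For $m,w$ as in \eqref{m} and \eqref{w}, Theorem \ref{th1} holds with $f=m(F-\mu)$ and with $D(t)$ in place of $e^{-\la_*t^{\rho_0}}$, part {\rm(iii)} being asserted for $\ta<\beta$.

Moreover, let $k>5$ and $M>0$. If $F_0\ge0$ satisfies \eqref{cons} and $\|\jb v^k(F_0-\mu)\|_\infty\le M$, and $\|F_0-\mu\|_1$ is small in terms of $k$ and $M$, then the solution is global and
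\begin{equation}\label{poly}
\|\jb v^2(F(t)-\mu)\|_1\le C(1+t)^{-(k-5)/|\vr|}.
\end{equation}
If also $F_0\ge c\jb v^{-k}$ for large $|v|$, the reverse inequality holds for large $t$ with a positive constant.
\end{theorem}

Theorem \ref{th1} is the case $a=1/4$, $\beta=2$, so we prove only Theorem \ref{th2}.

\begin{remark}
The specular estimate of \cite{LY} is stated in a weighted norm whose weight is at most $w_{q,\ta}^{3/4}$ for large $t$. Interpolating in {\rm(i)} gives the exponent $\rho_0$ in that norm too. The range $k>5$ is exactly the one in which the bound on $F_0$ forces finite energy.
\end{remark}

\begin{remark}
Reflections can accumulate in general domains \cite{Hal}, and we do not remove \eqref{G}. It is used only in Section \ref{cyc}. The constant $\la_*$ is explicit and independent of $\Om$, but $\vps$ and $C$ come from compactness arguments.
\end{remark}

We comment on the proof. The time-velocity weight of \cite{DYZ,LY} retains a fixed part of the exponential weight, and it spends the rest mostly at early times. We instead fix a terminal time $t_*$, as in the velocity splitting of \cite{Caf}, and use $mw^{1-t/t_*}$. The damping rate becomes $\nu+t_*^{-1}\log w$, whose minimum is essentially $\la_*t_*^{\rho_0-1}$. At large velocities $K$ is smaller than $\nu$ by a factor $|v|^{-\beta}$, which costs only a bounded factor in the final estimate. Since the target rate is slower than any exponential, bounded velocities need only a qualitative decay statement for the linearized equation.

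That statement rests on iterating Duhamel's formula, as in \cite{Vi,Guo10}. Without convexity, one free flight from a given point need not give an estimate that is uniform in the point. We show that three successive flights do. The same estimate carries large data into the small regime in finite time, following the general strategy of \cite{DW}.

Section \ref{pre} contains the estimates on the collision operator. Section \ref{SVP} proves existence and the upper bound. Section \ref{opt} proves the remaining assertions.

\subsection{Notations and Norms}
We write $\jb v=(1+|v|^2)^{1/2}$ and $h_\pm=\max(\pm h,0)$. The norm of $L^p(\Om\times\R^3)$ is $\|\cdot\|_p$. For a radial weight $\fm$ we put
\[
\|h\|_\fm=\|\fm h\|_\infty,\qquad\|h\|_{(k)}=\|\jb v^kh\|_\infty,\qquad\|h\|_\CE=\|\jb v^2h\|_1 .
\]
The positive constants $C$ and $c$ may change from line to line, and $A\sim A'$ means $cA\le A'\le CA$.

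\section{Preliminary}\label{pre}

Put $E=|u|^2+|v|^2=|u'|^2+|v'|^2$. We have
\[
|u'-v|=|u-v|\sin\phi,\qquad|v'-v|=|u-v|\cos\phi,\qquad|u'-v'|=|u-v|.
\]
Rotation invariance about $v$ and scaling therefore give, for $H\ge0$,
\begin{equation}\label{cov}
\iint b_0H(u',\phi)\,d\omega du=\iint b_0\,\sin^{-3}\!\phi\;H(y,\phi)\,d\omega dy,
\end{equation}
where on the right $\phi$ is measured from a fixed axis. The same holds with $v'$ and $\cos\phi$ in place of $u'$ and $\sin\phi$.

\begin{lemma}\label{basic}
For a nonincreasing $\varphi:[0,\infty)\to[0,1]$ let
\[
I_\varphi(v)=\iint B\,\big(\jb{u'}^{-4}+\jb{v'}^{-4}\big)\frac{\jb v^2}{1+E}\,\varphi(|u|)\,d\omega du .
\]
Then $I_\varphi\le C\nu$, and $I_\varphi(v)\le C\nu(v)\int_0^1\varphi(|v|y)\,y\,dy$ for $|v|\ge1$.
\end{lemma}
\begin{proof}
By \eqref{soft}, $b_0\,d\omega\le C\,d\sigma$ for $\sigma=(v'-u')/|u-v|\in\S^2$. Under $d\sigma$, both $|u'|^2$ and $|v'|^2$ are uniformly distributed on $[z_-,z_+]$, where $2z_\pm=E\pm\sqrt{E^2-4(u\cdot v)^2}$. The mean of $(1+z)^{-2}$ over this interval is $(1+z_-)^{-1}(1+z_+)^{-1}$. Since $z_-\ge(u\cdot v)^2/E$ and $z_+\ge E/2$,
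\[
I_\varphi\le C\int\frac{|u-v|^\vr\jb v^2\varphi(|u|)}{(1+E)^2(1+(u\cdot v)^2/E)}\,du .
\]
This is bounded for $|v|\le1$. For $r=|v|\ge1$ put $v=re$ and $u=rz$. The region $|z-e|\le1/2$ contributes at most $Cr^{\vr-1}\varphi(r/2)$. Elsewhere $|u-v|^\vr\le Cr^\vr$, and with $y=|z|$,
\[
\int_{-1}^1\frac{d\tau}{1+r^2y^2\tau^2/(1+y^2)}\le\frac{\pi\sqrt{1+y^2}}{ry}.
\]
So the rest is at most $Cr^\vr\int_0^\infty\varphi(ry)\,y(1+y^2)^{-3/2}dy$. The monotonicity of $\varphi$ finishes the proof.
\end{proof}

Fix $m$ and a number $a_1\in(0,1/2)$, with $a+a_1<1/2$ if $\beta=2$. Let
\[
\CW=\big\{e^{\psi(|v|^2)}:\ \psi\text{ concave on }[0,\infty),\ \psi(0)=0,\ 0\le\psi'\le a_1\big\}.
\]
This class is closed under taking powers in $[0,1]$. For $W\in\CW$ and $\fm=mW$, subadditivity gives
\begin{equation}\label{sub}
W(v)\le W(u')W(v'),\qquad\fm(v)\le\fm(u')\fm(v'),\qquad\fm\le Ce^{a_2|v|^2},
\end{equation}
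with $a_2<1/2$ and $C$ independent of $W$.

If $\ta=2$, we take $a_1=q/4$, so that $w\in\CW$. If $\ta<2$, then for arbitrarily small $\de>0$ there is $W_\de\in\CW$ with
\begin{equation}\label{Wd}
\de w\le W_\de\le w,\qquad W_\de=\de w\ \text{ for large }|v|.
\end{equation}
Indeed, write $w=e^{\psi_w(|v|^2)}$ and take $\psi'=\min\{\psi_w',\psi_w'(y_0)\}$ with $y_0$ large. Then $-\log\de=\psi_w(y_0)-y_0\psi_w'(y_0)$, which tends to infinity with $y_0$.

\begin{lemma}\label{K}
Let $\fm=mW$ with $W\in\CW$. The constants below do not depend on $W$.

{\rm(a)} We have $\fm Q^+(1/\fm,1/\fm)+\nu[1/\fm]\le C\nu$. Hence
\begin{equation}\label{Q}
\fm|Q(g_1,g_2)|\le C\nu\|g_1\|_\fm\|g_2\|_\fm .
\end{equation}
This also holds for $m=\jb v^k$ with any $k\ge4$.

{\rm(b)} We have $\fm\overline K(1/\fm)\le C\nu$. Moreover there are $R_0\ge1$, $C_1>0$ and $c_*\in[\frac12,1)$ such that, for $|v|\ge R_0$,
\[
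\fm\overline K(1/\fm)\le c_*\ka,\qquad\text{where}\quad
\ka=\begin{cases}c_*\nu,&\beta=0,\\ C_1|v|^{-\beta}\nu\le\nu/2,&\beta>0.\end{cases}
\]
This also holds for $m=\jb v^l$ with any $l>5+\vr$.

{\rm(c)} Let $\mathcal R h=Q^+(h,\jb\cdot^{-5})+Q^+(\jb\cdot^{-5},h)+\nu[h]$. For each $\eta>0$ there is $C_\eta$ such that $0\le h\le\jb v^{-5}$ implies $\sup_v\mathcal Rh\le\eta+C_\eta\int h\,dv$.
\end{lemma}
\begin{proof}
(a) The bound on $\nu[1/\fm]$ follows from $1/\fm\le C\jb v^{-4}$. For the gain term we may take $W=1$, by \eqref{sub}. If $\beta=2$, then $m(v)/(m(u')m(v'))=e^{-a\jb u^2}$, and the bound is immediate. If $\beta<2$ and, say, $|v'|\ge|u'|$, then
\[
\frac{m(v)}{m(u')m(v')}\le C\jb{u'}^{-4}\frac{\jb v^2}{1+E},
\]
and Lemma \ref{basic} applies. For polynomial $m$ this inequality follows from $\jb{v'}^2\ge(1+E)/2$. For $0<\beta<2$ it follows from $(2+E)^{\beta/2}\le\jb{v'}^\beta+(2^{\beta/2}-1)\jb{u'}^\beta$, together with the fact that $e^{ay^{\beta/2}}/y$ is comparable to an increasing function on $[1,\infty)$.

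(b) The term $\fm\mu\nu[1/\fm]$ is $O(e^{-c|v|^2})$. We estimate $\iint B\mu(u')\fm(v)/\fm(v')$; the other half of $K_2$ is treated by exchanging $u'$ and $v'$.

Where $|u|\le2|u'|$, \eqref{sub} gives
\[
\mu(u')\frac{\fm(v)}{\fm(v')}\le Ce^{-c|u'|^2}\le C\jb{u'}^{-4}\frac{\jb v^2}{1+E}e^{-c'|u|^2}.
\]
By Lemma \ref{basic} this region contributes $O(\nu\jb v^{-2})$.

Where $|u|>2|u'|$, we have $|v'|^2\ge|v|^2+\frac34|u|^2$. Hence
\[
\frac{\fm(v)}{\fm(v')}\le\frac{m(v)}{m(v')}\le\frac{C\jb v^2}{1+E},
\]
since $l>2$ in the polynomial case. This proves the bound $C\nu$. If $\beta>0$ and $|v|\ge1$, the last inequality holds with the extra factor $\varphi(|u|)=\exp(-c|v|^\beta\min\{|u|/|v|,1\}^2)$. Lemma \ref{basic} then gives $C\nu|v|^{-\beta}$.

It remains to treat the second region for $m=\jb v^l$. By Lemma \ref{basic}, the part $|u'|>N$ contributes at most $\vps_N\nu$, where $\vps_N\to0$ as $N\to\infty$. If $|u'|\le N<|v|/2$, then
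\[
|u-v|\ge\frac{|v|-N}{\sin\phi},\qquad|v'|\ge|u-v|-N\ge\frac{|v|-2N}{\sin\phi}.
\]
By \eqref{cov}, this part is at most $\jb v^l(|v|-2N)^{\vr-l}\sqrt{2\pi}\int b_0\sin^{l-\vr-3}\phi\,d\omega$. The other half of $K_2$ gives the same expression with $\cos\phi$. Therefore, uniformly in $W$,
\[
\limsup_{|v|\to\infty}\frac{\fm\overline K(1/\fm)}\nu\le\frac{\int b_0(\sin^{l-\vr-3}\phi+\cos^{l-\vr-3}\phi)\,d\omega}{\int b_0\,d\omega}<1,
\]
because $l-\vr-3>2$.

(c) All three integrands are at most $B\jb u^{-5}$. So the set where $\min\{|u-v|,\sin\phi,\cos\phi\}<\de$ contributes $o(1)$ as $\de\to0$, uniformly in $v$. By \eqref{cov}, its complement contributes at most $C\de^{\vr-3}\int h\,dv$.
\end{proof}

By \eqref{Q}, Picard iteration solves \eqref{BE} on a time interval depending only on $\|g_0\|_\fm$. The solution is unique, by the case $\fm=\jb v^4$. The function $\|g(t)\|_\fm$ is locally Lipschitz, and the solution continues as long as this function stays bounded. To see that $F\ge0$, iterate instead the equation $\CT F+AF=Q^+(F,F)+(A-\nu[F])F$ with a large constant $A$.

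The elements of $\CN$ are collision invariants and are constant along $\Phi_t$. Hence $\Pi Q=0$ and $\Pi g(t)=\Pi g_0$. Similarly, the linearized equation
\begin{equation}\label{lin}
\CT g+\nu g=Kg
\end{equation}
defines a semigroup $S(t)$ with $\|S(t)g\|_\fm\le e^{Ct}\|g\|_\fm$ and $S(t)\Pi=\Pi S(t)=\Pi$.

The next lemma introduces the weight that gives the exact rate.

\begin{lemma}\label{term}
Let $m$ be as in Lemma \ref{K}{\rm(b)}, $W\in\CW$ and $0<t_*\le\infty$. Suppose that
\begin{equation}\label{La}
0\le\La\le\inf_{|v|\ge R_0}\{\nu-\ka+t_*^{-1}\log W\},
\end{equation}
and put $\fm_t=mW^{1-t/t_*}$ and $\alpha=\nu+t_*^{-1}\log W-\La$.

{\rm(a)} Let $t_1\le t_*$ and $X=\sup_{t\le t_1}e^{\La t}\|h(t)\|_{\fm_t}<\infty$. Suppose that $|\CT h+\nu h|\le\overline K|h|+H(t,|v|)$ for $|v|\ge R_0$. Then, for $t\le t_1$ and $|v|\ge R_0$,
\begin{equation}\label{duh}
e^{\La t}\fm_t\big|h(t)-e^{-\nu t}h(0)\circ\Phi_{-t}\big|\le c_*X\min\Big\{\frac\ka\alpha,\ka t\Big\}+\int_0^te^{-\alpha(t-s)+\La s}\fm_sH\,ds .
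\end{equation}
There $\ka\le\alpha$, $\nu\le\alpha+\La$ and $e^{\La t}\fm_te^{-\nu t}\le mW$.

{\rm(b)} There is $C_2$, depending only on $m,w,a_1$, such that if $W\ge\de w$ and $t_*$ is large, then \eqref{La} holds for the number $\La$ defined by
\begin{equation}\label{La2}
e^{-\La t_*}=e^{C_2}\de^{-1}D(t_*).
\end{equation}
This $\La$ tends to $0$ as $t_*\to\infty$. Also $\sup_ve^{-\nu t}/w\le CD(t)$.
\end{lemma}
\begin{proof}
(a) We have $(\CT+\alpha)(e^{\La t}\fm_th)=e^{\La t}\fm_t(\CT+\nu)h$, and $\alpha$ is constant along the flow. Apply Lemma \ref{K}(b) with the weight $W^{1-t/t_*}\in\CW$ and integrate.

(b) It suffices to show that $(\nu-\ka)t+\log w\ge-\log D(t)-C_2$ for $t\ge1$ and $r=|v|\ge R_0$. For $\ta=0$ this follows from $\nu-\ka\ge cr^\vr$. For $\ta>0$, \eqref{nu} gives
\[
\nu-\ka\ge\max\{cr^\vr,\ \nu_0r^\vr-Cr^{\vr-\beta}\}.
\]
Recall that $tr_t^\vr\sim r_t^\ta\sim t^{\rho_0}$. Fix $\eta$ so small that $cr^\vr t\ge\la_*t^{\rho_0}$ for $r\le\eta r_t$. For $r\ge\eta r_t$, the error satisfies $Ctr^{\vr-\beta}\le Cr_t^{\ta-\beta}\le C$, while $\nu_0r^\vr t+qr^\ta/4\ge\la_*t^{\rho_0}$.
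\end{proof}

\section{Specular reflection boundary value problem}\label{SVP}

\subsection{Specular cycles}\label{cyc}
Along a ray, $\na\xi(Y)\cdot Y'$ is bounded and has bounded derivative between contacts. At a reflection it drops by $|\na\xi|$ times the size of the jump of $Y'$. Hence
\begin{equation}\label{BV}
\text{the total variation of $Y'$ on $[0,L]$ is at most }C(1+L).
\end{equation}
The following lemma is essentially due to Melrose and Sj\"ostrand \cite{MS}. We include a proof.

\begin{lemma}\label{geo}
Condition \eqref{G} holds if $\Om$ is $C^3$ and $\na^2\xi>0$ on tangent vectors, or if $\Om$ is $C^\infty$ and of finite type.
\end{lemma}
\begin{proof}
Suppose that the contacts accumulate. By \eqref{BV}, $Y$ and $Y'$ have limits at the accumulation length. Reverse the ray, so that contacts accumulate at $s=0^+$. Let $d$ be the signed distance to $\pa\Om$, positive inside, and put
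\[
z=d(Y),\qquad p=z',\qquad U=Y'-p\na d,\qquad\chi=-\na^2d(Y)(U,U).
\]
Rolle's theorem gives $p(0^+)=0$. The quantities $|p|$ and $Z=(Y,U)$ are continuous across contacts. Since $\na^2d\,\na d=0$, between contacts we have
\[
p'=-\chi,\qquad Z'=\mathcal H(Z)+O(|p|),\qquad\mathcal H(Z)=(U,\chi\na d).
\]
So $\mathsf e=p^2/2+\chi z$ is continuous, $\mathsf e(0)=0$ and $\mathsf e'=\chi'z$. In the convex case $\chi\ge c$ and $|\chi'|\le C$. Thus $\mathsf e'\le C\mathsf e$ and $z\equiv0$, which is absurd.

In the smooth case let $Z_0=(Y_0,U_0)$ solve $Z_0'=\mathcal H(Z_0)$, $Z_0(0)=Z(0)$, and let $\chi_0$ be the corresponding value of $\chi$. Then
\[
|Z-Z_0|\le C\int_0^s|p|,\qquad|p|\le\int_0^s\big(|\chi_0|+C|Z-Z_0|\big).
\]
If $\chi_0=O(s^j)$, it follows that $p$ and $\chi'-\chi_0'$ are $O(s^{j+1})$, and that $z$, $Z-Z_0$ and $\chi-\chi_0$ are $O(s^{j+2})$. If this held for every $j$, then $Y_0''=\chi_0\na d$ would vanish to infinite order. The line $Y(0)+sY'(0)$ would then have contact of infinite order. Hence $\chi_0=c_0s^j+O(s^{j+1})$ for some $j\geq0$ and $c_0\ne0$.

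If $c_0<0$, then $z\ge0$ is strictly convex between consecutive zeros, which is impossible. If $c_0>0$, then $\mathsf e'\le(j+1)\mathsf e/s$ for small $s$, while $0\le\mathsf e=O(s^{2j+2})$. So $s^{-j-1}\mathsf e$ is nonincreasing and tends to $0$ at $s=0$. Again $z\equiv0$.
\end{proof}

For $L>0$, $x\in\Om$ and a bounded Borel function $\varphi$, set
\[
\CP\varphi(x)=\int_{\{e:\ Y(\cdot\,;x,e)\text{ regular}\}}\int_0^L\varphi(Y(\ell;x,e))\,d\ell\,de .
\]

\begin{proposition}\label{P3}
Assume \eqref{G}. Then almost every ray is regular, and $\CP$ is bounded on $L^1(\Om)$. If $0\le\varphi_n\le C$ and $\varphi_n\to0$ in $L^1(\Om)$, then $\sup_\Om\CP^3\varphi_n\to0$.
\end{proposition}
\begin{proof}
Let $\Om_1$ be the set of $x\in\Om$ from which almost every direction is regular. Let $\Om_2$ be the set of $x\in\overline\Om$ from which almost every direction is tame.

\noindent{\it Step 1. Exceptional lines.}
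The oriented lines $y+\R e$ form a four-dimensional manifold with symplectic form $de\wedge dy$. Near a line meeting $\pa\Om$ transversally at a given point, reflection at that point is a $C^1$ local diffeomorphism of this manifold. It is symplectic, because it preserves $e\cdot dy$ for $y\in\pa\Om$. Countably many such maps describe all reflections. Let $\mathcal G$ be the countable family of their finite compositions, including the identity. Each segment of a ray lies on the image of its initial line under some $\Psi\in\mathcal G$.

The unit tangent bundle of $\pa\Om$ is a three-dimensional $C^1$ manifold, and $(y,e)\mapsto y+\R e$ maps it onto the tangent lines. So these form a null set for the Hausdorff measure $\mathcal H^4$. If $\na^2\xi(y)(e,e)=0$, then $(e,0)$ is tangent to the bundle and lies in the kernel of the differential. By the area formula, the lines with a degenerate contact form an $\mathcal H^3$-null set.

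Take preimages under $\mathcal G$ and use \eqref{G}. The initial lines of non-regular rays form an $\mathcal H^4$-null set, and those of non-tame rays form an $\mathcal H^3$-null set. In particular $\Om_1$ has full measure. The $L^1$ bound for $\CP$ follows from Liouville's theorem.

Let $\gamma$ be a Lipschitz curve in $\overline\Om$ with $|\gamma'|=1$ a.e. The Lipschitz map $(\ell,e)\mapsto\gamma(\ell)+\R e$ has rank three wherever $\gamma'(\ell)$ exists and is not parallel to $e$. By the area formula, it pulls back $\mathcal H^3$-null sets to null sets. Hence
\begin{equation}\label{curve}
\gamma(\ell)\in\Om_2\quad\text{for a.e. }\ell .
\end{equation}

\noindent{\it Step 2. Nondegeneracy.}
Fix $x$ and $\Psi\in\mathcal G$, and write $\Psi(x+\R e)=\tilde y(e)+\R\tilde e(e)$. The Jacobian of $(\ell,e)\mapsto\tilde y+\ell\tilde e$ is $\pm\det(A_0+\ell A_1)$. Here the $2\times2$ matrices $A_0,A_1$ are the components of $d\tilde y,d\tilde e$ orthogonal to $\tilde e$. The lines through $x$ form a Lagrangian submanifold, and so does their image. Thus $A_0^TA_1$ is symmetric and $\ker A_0\cap\ker A_1=0$. It follows that
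\[
(A_0+iA_1)^*(A_0+iA_1)=A_0^TA_0+A_1^TA_1>0 .
\]
So the polynomial $\det(A_0+\ell A_1)$ is not identically zero, and it has at most two roots. Consequently the map above pulls back null sets to null sets. Since $\mathcal G$ is countable,
\begin{equation}\label{O1}
x\in\Om_2\quad\Longrightarrow\quad Y(\ell;x,e)\in\Om_1\ \text{ for a.e. }(\ell,e).
\end{equation}

\noindent{\it Step 3. If $x_n\to x\in\Om_1$, then $\CP\varphi_n(x_n)\to0$.}
For a.e.\ $(\ell,e)$, the map $Y$ is $C^1$ near $(\ell,x,e)$. By Step 2 its Jacobian in $(\ell,e)$ is nonzero there. On a fixed neighborhood of $(\ell,e)$ and for large $n$, the maps $Y(\cdot\,;x_n,\cdot)$ are then injective, with Jacobians bounded away from zero. This neighborhood contributes at most $C\|\varphi_n\|_{L^1}$. Finitely many such neighborhoods cover $[0,L]\times\S^2$ up to a set of arbitrarily small measure.

\noindent{\it Step 4. If $x_n\in\Om$ and $x_n\to x\in\Om_2$, then $\CP^2\varphi_n(x_n)\to0$.}
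Let $(x,e)$ be tame. We claim that $Y(\ell;x_n,e)\to Y(\ell;x,e)$ along those $n$ for which $(x_n,e)$ is regular. This follows by induction over the finitely many contacts in $[0,L]$. At a transversal contact it is the implicit function theorem.

Near a diffractive contact, $\xi$ is strictly concave along all nearby lines. If a nearby ray is reflected there, the reflection point tends to the contact point and the angle tends to zero. After this reflection $\xi$ is decreasing and concave along the ray, so no second reflection occurs in a fixed neighborhood. This proves the claim. Now \eqref{O1}, Step 3 and dominated convergence apply.

\noindent{\it Step 5. Conclusion.}
Let $Y_n$ be any regular rays. By \eqref{BV} and Helly's theorem, along a subsequence $Y_n\to\gamma$ uniformly on $[0,L]$ and $Y_n'\to\gamma'$ a.e. Thus $|\gamma'|=1$ a.e. By \eqref{curve} and Step 4, $\int_0^L\CP^2\varphi_n(Y_n(\ell))\,d\ell\to0$ along this subsequence. Since the rays were arbitrary, these integrals tend to zero uniformly over all regular rays. Integration in $e$ completes the proof.
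\end{proof}

\subsection{$L^\infty$ estimate on finite time intervals}
In this subsection $\fm$ is a fixed radial weight comparable to some $mW$, with $m$ as in \eqref{m}.

\begin{proposition}\label{fin}
For each $M>0$ there is $G(t,|v|)\ge0$ such that $G(0)=M/\fm$, $\fm G$ is bounded, $\sup_vG(t,v)\to0$ as $t\to\infty$, and the following holds. Given $T,M',\eta>0$, there is $\vps>0$ such that every solution of \eqref{BE} or \eqref{lin} on $[0,T']\subset[0,T]$ with
\[
\|g_0\|_\fm\le M,\qquad\sup_{t\le T'}\|g(t)\|_\fm\le M',\qquad\|g_0\|_1\le\vps
\]
satisfies $|g|\le G+\eta$.
\end{proposition}
\begin{proof}
\noindent{\it Step 1. The majorant.}
Define radial functions by $G_0=0$ and
\[
\pa_tG_{j+1}+(\nu-\nu[G_j])G_{j+1}=\overline KG_j+Q^+(G_j,G_j),\qquad G_{j+1}(0)=M/\fm .
\]
We claim that $\fm G_j$ is bounded and that $\de_j(t)=\|G_j(t)\|_{(4)}\to0$. Suppose this holds for $j$. Then $\nu[G_j]\le C\de_j\nu$, so
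\[
\exp\Big(-\int_s^t(\nu-\nu[G_j])\Big)\le Ce^{-\nu(t-s)/2}.
\]
By Lemma \ref{K}, the right side of the equation is at most $C\nu\min\{1/\fm,\de_j\}$. Hence $\fm G_{j+1}$ is bounded, and $G_{j+1}(t)\to0$ locally uniformly in $v$. Since $1/\fm\le C\jb v^{-5}$, the claim follows for $j+1$. We take $G=G_4$.

\noindent{\it Step 2. The excess.}
Constants may now depend on $M,M',T$. Put
\[
h_j=(|g|-G_j)_+\le C\jb v^{-5},\qquad n_j(t,x)=\int h_j\,dv,\qquad\bar n_j(x)=\int_0^{T'}n_j\,dt .
\]
For either equation,
\[
\CT|g|+\nu|g|\le\overline K|g|+Q^+(|g|,|g|)+\nu[|g|]\,|g| .
\]
Insert $|g|\le G_j+h_j$ in the arguments of $\overline K$, $Q^+$ and $\nu[\cdot]$. This gives
\[
(\CT+\nu-\nu[G_j])(|g|-G_{j+1})\le C\,\mathcal Rh_j,
\]
and $|g|-G_{j+1}\le0$ initially. By Lemma \ref{K}(c), for every $\eta>0$,
\begin{equation}\label{hj}
h_{j+1}(t,x,v)\le\eta+C_\eta\int_0^tn_j(s,X_{s-t}(x,v))\,ds .
\end{equation}

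We integrate in $v$. The region $|v|>N$ contributes $O(N^{-2})$ to $n_{j+1}$. For $|v|\le N$ we use \eqref{hj} with $\eta N^3$ small, and we discard the times $t-s<\de$ at the cost $O(C_\eta N^3\de)$. For $v=-re$ we have $X_{s-t}(x,v)=Y(\ell;x,e)$ with $\ell=r(t-s)$, and $r^2dr\le N^2\de^{-1}d\ell$ on the remaining times. Thus for every $\eta>0$ there are $L$ and $C_\eta$ such that
\[
n_{j+1}(t,x)\le\eta+C_\eta\CP\bar n_j(x).
\]
Apply this for $j=2,1,0$, choosing each $\eta$ after the preceding constants. Since $\CP$ increases with $L$, for every $\eta>0$ there are $L$ and $C_\eta$ with
\[
n_3\le\eta+C_\eta\CP^3\bar n_0 .
\]

Finally, the change of variables $(u,v)\mapsto(u',v')$ and Gronwall's inequality give $\|g(t)\|_1\le C\|g_0\|_1$. Along any sequence of solutions with $\|g_0\|_1\to0$, the bounded functions $\bar n_0$ therefore tend to zero in $L^1$. Proposition \ref{P3} gives $\|n_3\|_{L^\infty}\to0$. Then \eqref{hj} gives $h_4\to0$ uniformly.
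\end{proof}

For the linearized equation we obtain the following consequence: for every $\eta>0$ there are $T$ and $C_\eta$ such that
\begin{equation}\label{L1Li}
\|S(T)g\|_\infty\le\eta\|g\|_\fm+C_\eta\|g\|_1 .
\end{equation}
Indeed, normalize $\|g\|_\fm=1$ and choose $T$ with $G(T)\le\eta/2$. Use Proposition \ref{fin} if $\|g\|_1\le\vps$, and the bound $e^{CT}$ otherwise.

\subsection{Decay for the linearized equation}
\begin{proposition}\label{ldec}
For $k>5$ there is a function $\epsilon(t)\to0$ such that
\[
\|(S(t)-\Pi)g\|_\infty\le\epsilon(t)\|g\|_{(k)}.
\]
\end{proposition}
\begin{proof}
We first work with the weight $m_0=e^{\jb v^2/3}$.

\noindent{\it Step 1. Boundedness.}
Let $g(t)=S(t)g_0$ and $f=g/\sqrt\mu$, so that $\CT f+\mathbf Lf=0$. We use the following facts from \cite{Guo03}. The operator $\mathbf L$ is bounded and symmetric on $L^2_v$, its kernel is spanned by $\{1,v,|v|^2\}\sqrt\mu$, and
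\[
(\mathbf Lf,f)\ge c\|\nu^{1/2}(I-\FP)f\|_{L^2_v}^2,
\]
where $\FP$ is the orthogonal projection onto the kernel. Hence $\|f(t)\|_2$ is nonincreasing, and
\begin{equation}\label{en}
\|g(t)\|_1^2+\int_0^t\|\nu^{1/2}(I-\FP)f\|_2^2\,ds\le C\|g_0\|_{m_0}^2 .
\end{equation}
Let $X=\sup_{t\le t_1}\|g(t)\|_{m_0}$. For $|v|\ge R_0$, Lemma \ref{term} with $W=1$ and $\La=0$ gives $m_0|g|\le\|g_0\|_{m_0}+c_*X$. For $|v|\le R_0$, \eqref{L1Li} and \eqref{en} give $m_0|g|\le X/2+C\|g_0\|_{m_0}$ when $t\ge T$, and the bound $e^{CT}$ covers $t\le T$. Thus $X\le C\|g_0\|_{m_0}$, uniformly in $t_1$.

\noindent{\it Step 2. Decay.}
We argue by compactness, as in \cite{Guo10,LY}. Suppose that there are solutions with $\|g_n(0)\|_{m_0}\le1$, $\Pi g_n=0$ and $\|f_n(t_n)\|_2\ge\de>0$, where $t_n\to\infty$. By \eqref{en}, the dissipation tends to zero on some unit subinterval of $[0,t_n]$. Translate this interval to $(0,1)$. There $\|f_n(t)\|_2\ge\de$, and $|f_n|\le Ce^{-|v|^2/12}$ by Step 1. So $(I-\FP)f_n$ and $\CT f_n=-\mathbf Lf_n$ tend to zero in $L^2((0,1)\times\Om\times\R^3)$.

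By the averaging lemma \cite{GLPS}, if $f_n$ and $(\pa_t+v\cdot\na_x)f_n$ are bounded in $L^2$, then their averages against a compactly supported bounded function of $v$ are relatively compact in $L^2_{\rm loc}$. With the pointwise bound, this shows that a subsequence converges in $L^2$ to
\[
f=(\mathsf a+\mathsf b\cdot v+\mathsf c|v|^2)\sqrt\mu\ne0,
\]
and $f$ is constant along the flow. In the interior this means
\[
\na\mathsf c=0,\qquad\pa_t\mathsf c\,|v|^2+v\cdot\na\mathsf b\,v=0,\qquad\pa_t\mathsf b+\na\mathsf a=0,\qquad\pa_t\mathsf a=0 .
\]
So $\mathsf b+\mathsf c'(t)x$ is a rigid field and $\pa_t^2\mathsf b=0$. In particular all coefficients are polynomials in $(t,x)$. Invariance across reflections gives $\mathsf b\cdot n=0$ on $\pa\Om$, and the divergence theorem gives $\mathsf c'=0$. Then $\na\mathsf a=-\pa_t\mathsf b$ is divergence free and tangent to $\pa\Om$, so it vanishes. Hence $\sqrt\mu f\in\CN\mu$. Since $\Pi(\sqrt\mu f)=0$, we get $f=0$, a contradiction.

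Together with Step 1 and \eqref{L1Li}, this proves
\begin{equation}\label{gdec}
\|(S(t)-\Pi)g\|_\infty\le\epsilon_0(t)\|g\|_{m_0},\qquad\epsilon_0\text{ bounded},\quad\epsilon_0(t)\to0 .
\end{equation}

\noindent{\it Step 3. Polynomial weights.}
We use a splitting as in \cite{GMM}. Choose $l$ with $5+\vr<l<\min\{5,k+\vr\}$, and let $R_0$ correspond to $m=\jb v^l$. Let $S_0(t)$ be the semigroup of $\CT h+\nu h=\mathbf 1_{|v|\ge R_0}Kh$, and let $K_0=\mathbf 1_{|v|<R_0}K$. By Lemma \ref{K}(b), $\|K_0h\|_{m_0}\le C\|h\|_{(l)}$.

Apply Lemma \ref{term} to $h=S_0(t)g$, with $w=\jb v^{k-l}$ and a fixed $W=W_\de$. For $|v|<R_0$ we have $|h|\le e^{-ct}\|g\|_\infty$. So for $\La\le c$ we get $X\le C\|g\|_{(k)}+c_*X$. Take first $t_*=\infty$, $\La=0$, and then $t_*=t$ with \eqref{La2}. This gives
\begin{equation}\label{S0}
\|S_0(t)g\|_{(k)}+(1+t)^{(k-l)/|\vr|}\|S_0(t)g\|_{(l)}\le C\|g\|_{(k)} .
\end{equation}
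Splitting velocities at $\jb v=(1+t)^{1/|\vr|}$ and using $l<5<k$, we deduce
\begin{equation}\label{S0E}
\|S_0(t)g\|_\CE+\|S_0(t)g\|_\infty\le C(1+t)^{-(k-5)/|\vr|}\|g\|_{(k)} .
\end{equation}
Apply $I-\Pi$ to Duhamel's formula:
\begin{equation}\label{split}
(S(t)-\Pi)g=(I-\Pi)S_0(t)g+\int_0^t(S(t-s)-\Pi)K_0S_0(s)g\,ds .
\end{equation}
Since $k-l>|\vr|$, the function $(1+s)^{-(k-l)/|\vr|}$ is integrable. The proposition now follows from \eqref{gdec}--\eqref{split} and dominated convergence.
\end{proof}

\subsection{Nonlinear existence and time decay}
The uniformity in $W$ in the next statement is what will allow large amplitudes.

\begin{proposition}\label{small}
Given $m$ as in \eqref{m} and $a_1$, there are $\vps_0,\la_0,C>0$ with the following property. If $W\in\CW$, $\Pi g_0=0$ and $\|g_0\|_{mW}\le\vps_0$, then the solution of \eqref{BE} is global. For every $t_*\in(0,\infty]$ and every $\La\le\la_0$ satisfying \eqref{La},
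\begin{equation}\label{X}
\sup_{t\le t_*}e^{\La t}\|g(t)\|_{\fm_t}\le C\|g_0\|_{mW}.
\end{equation}
The same holds for \eqref{lin} without smallness.
\end{proposition}
\begin{proof}
Let $X=X(t_1)$ be the supremum in \eqref{X} over $t\le t_1$. By \eqref{Q}, we may apply Lemma \ref{term} with $H=C\nu e^{-2\La s}X^2/\fm_s$. The key point is that $\nu\le\alpha+\La$ gives
\begin{equation}\label{key}
\int_0^te^{-\alpha(t-s)}\nu e^{-\La s}ds\le\int_0^t\big(\alpha e^{-\alpha(t-s)}+\La e^{-\La s}\big)ds\le2 .
\end{equation}
Hence $e^{\La t}\fm_t|g|\le\|g_0\|_{mW}+c_*X+CX^2$ for $|v|\ge R_0$.

For $|v|\le R_0$ we have $\fm_t\le C$, uniformly in $W$. Fix $k>5$ with $\jb v^k\le Cm$, so that $\|g(s)\|_{(k)}\le Ce^{-\La s}X$. For $t\ge T$, Duhamel's formula on $[t-T,t]$ and Proposition \ref{ldec} give
\begin{equation}\label{bulk}
\|g(t)\|_\infty\le\epsilon(T)\|g(t-T)\|_{(k)}+C_T\sup_{t-T\le s\le t}\|g(s)\|_{(k)}^2 .
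\end{equation}
Fix $T$ large and put $\la_0=1/T$, so that $e^{\La T}\le e$. Then $e^{\La t}\fm_t|g|\le X/2+CX^2$ for $|v|\le R_0$ and $t\ge T$. For $t\le T$, Duhamel's formula on $[0,t]$ gives the bound $C\|g_0\|_{mW}+CX^2$. Altogether
\[
(1-c_*)X\le C\|g_0\|_{mW}+CX^2 .
\]

The function $X(t_1)$ is continuous, and $X(0)=\|g_0\|_{mW}$. Indeed, $W^{-t/t_*}$ is at most one and is continuous in $L^\infty$ for $t>0$. A continuity argument with $t_*=\infty$ and $\La=0$ gives global existence. The same argument then gives \eqref{X} in general. For \eqref{lin} the quadratic terms are absent.
\end{proof}

Take $t_*=\infty$, and then $t_*=t$ with \eqref{La2}, noting that $\fm_{t_*}=m$. We obtain, for $W\sim w$,
\begin{equation}\label{rate}
\|g(t)\|_{mw}+D(t)^{-1}\|g(t)\|_m\le C_W\|g_0\|_{mw}\qquad\text{if }\ \|g_0\|_{mW}\le\vps_0 .
\end{equation}

\begin{proof}[The proof of Theorem \ref{th2}, part {\rm(i)}]
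If $\|g_0\|_{mw}\le\vps_0$, the result is \eqref{rate}, with $W=w$ or a fixed $W=W_\de$. This settles $\ta=2$. For $\ta<2$ it remains to prove the bounds with right sides $C(M)$ and $C(M)D(t)$.

Let $\fm=mw$, let $G$ be given by Proposition \ref{fin}, and put $A=1+\sup\fm G\ge1+M$. Choose $W=W_\de$ with $\de A\le\vps_0$. Choose $N$ such that $W=\de w$ for $|v|\ge N$, and then $T$ such that $mWG(T)\le\vps_0/2$ for $|v|\le N$.

As long as $t\le T$ and $\|g\|_\fm\le2A$, we have $|\CT(\fm g)|\le C_A\nu$. Since $\nu\to0$ at infinity, there is $N'\ge N$ such that $\fm|g|\le M+1\le A$ for $|v|\ge N'$. Apply Proposition \ref{fin} with $M'=2A$, and with $\eta$ so small that $\eta\fm\le\min\{1,\vps_0/2\}$ for $|v|\le N'$. If $\|g_0\|_1\le\vps$, then $\fm|g|\le A$ for $|v|\le N'$ as well.

By continuity the solution exists on $[0,T]$, with $\|g\|_\fm\le A$. Our choices give $\|g(T)\|_{mW}\le\vps_0$. Now apply \eqref{rate} from time $T$, and use $D(t-T)\le C_TD(t)$.
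\end{proof}

\section{Optimality of the decay rate}\label{opt}

\subsection{The lower bound}
\begin{proof}[The proof of Theorem \ref{th2}, part {\rm(ii)}]
Since $g_0\ge-\mu$ and $mw\mu\to0$ at infinity, \eqref{tail} holds with $mw(g_0)_+$ in place of $wf_0$. For $\ta=0$ put $r_t=t^{1/|\vr|}$. Consider the shell $\Sigma_t=\{r_t\le|v|\le r_t+1\}$ for large $t$. On it,
\begin{equation}\label{shell}
e^{-\nu t}/w\ge cD(t),\qquad\nu\int_0^tD(s)\,ds\le C .
\end{equation}
This is clear for $\ta=0$. For $\ta>0$ the function $D$ is integrable, and $\nu t+\log w=\la_*t^{\rho_0}+O(r_t^{\ta-2})$ by \eqref{nu} and Taylor's formula at the minimum point $r_t$. Also $|\nu[F]-\nu|\le C\nu D(t)$ by (i).

\noindent{\it Case 1, $\ta<2$.}
As in \cite{CCL}, we drop the gain term. Then $\CT F+\nu[F]F\ge0$, and \eqref{shell} gives $\|mF(t)\mathbf 1_{\Sigma_t}\|_\infty\ge cD(t)$. On $\Sigma_t$ we have $m\mu\le Ce^{-cr_t^2}=o(D(t))$. The lower bound for $\|g(t)\|_m$ follows.

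\noindent{\it Case 2, $\ta=\beta=2$.}
Here $m\mu$ need not be negligible, so we show that the negative part of $g$ decays faster. Since $F\ge\mu-g_-\ge0$, we have $Q^+(F,F)\ge\nu\mu-K_2g_-$. Therefore
\begin{equation}\label{neg}
\CT g+\nu[F]g\ge-K_2g_--\mu\nu[|g|].
\end{equation}
Define $h$ by
\[
\CT h+\nu h=K_2g_-+2\mu\nu[|g|],\qquad h(0)=(g_0)_- .
\]
From \eqref{neg} and $g_-\le\mu$ we get $g_-\le h\le C(1+t)\mu$. As $D$ is integrable, the damping factors generated by $\nu[F]$ and by $\nu$ are comparable. So \eqref{neg} also gives
\[
g(t)\ge c\,e^{-\nu t}(g_0)_+\circ\Phi_{-t}-Ch(t).
\]
By \eqref{shell}, it suffices to show that $\|h(t)\|_m=o(D(t))$.

Choose $q'>q$ such that $a+q'/4<1/2$ and $a'=a-(q'-q)/4>0$. Let $m'=e^{a'\jb v^2}$ and $w'=w_{q',2}$, and let $\la'>\la_*$ be the constant \eqref{lam} for $q'$. Since $m'w'\sim mw$, after decreasing $M_0$ part (i) gives $\|g(s)\|_{m'}\le Ce^{-\la's^{\rho_0}}$.

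Apply Lemma \ref{term} to $h$ with base weight $m$, with $W=w'$, and with $\La t_*=\la't_*^{\rho_0}-C_2$ for large $t_*$. For $s\le t_*$ we have $\La s\le\la's^{\rho_0}$, and so $\|g(s)\|_{m'}\le Ce^{-\La s}$. For $|v|\ge R_0$ the source satisfies
\[
e^{\La s}\fm_s\mu\nu[|g|]\le Ce^{-c|v|^2}\le C\ka\le C\alpha .
\]
For $|v|\le R_0$, the equation for $h$ directly gives $h\le Ce^{-\La t}$, because $\La\to0$ as $t_*\to\infty$. Also $\|h(0)\|_{mw'}\le C$. Thus $X\le C+c_*X$, which yields
\[
\|h(t_*)\|_m\le Ce^{-\la't_*^{\rho_0}}=o(D(t_*)).
\]

\noindent{\it Genericity.}
Condition \eqref{tail} is open, and the admissible data form a convex set. For small $c>0$, the function $g_1=c(I-\Pi)(1/(mw))$ is admissible, and $mwg_1\to c$ as $|v|\to\infty$. Since $mwg_0\ge-mw\mu\to0$, the datum $(1-\de)g_0+\de g_1$ satisfies \eqref{tail} for each $\de\in(0,1)$. This proves density.
\end{proof}

\subsection{The asymptotic profile}
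\begin{proof}[The proof of Theorem \ref{th2}, part {\rm(iii)}]
Let $\ta<\beta$. Note that $D(t-T)/D(t)\to1$ for fixed $T$. By (i) and \eqref{bulk} with $T$ arbitrary, $\|g(t)\|_\infty=o(D(t))$. So the assertion holds on every bounded set of velocities.

Take $W=W_\de$ with $\de$ small. By (i) and \eqref{Wd} there is a time $\tau$ with $\|g(\tau)\|_{mW}\le C\de\le\vps_0$, where $C$ is independent of $\de$. Apply Proposition \ref{small} from time $\tau$, with $t_*=t-\tau$ and $\La$ given by \eqref{La2}. Then $X\le C\de$. By \eqref{duh} and \eqref{key}, for $|v|\ge R_0$,
\begin{align*}
m\big|g(t)-e^{-\nu t_*}g(\tau)\circ\Phi_{-t_*}\big|&\le Ce^{-\La t_*}\big(X\min\{\ka/\alpha,\ka t_*\}+X^2\big)\\
&\le CD(t_*)\big(\min\{\ka/\alpha,\ka t_*\}+\de\big).
\end{align*}
If $\nu\ge2\La$, then $\alpha\ge\nu/2$, so $\ka/\alpha\le C|v|^{-\beta}$. If $\nu\le2\La$, then $\ka t_*\le C\La^{1+\beta/|\vr|}t_*$. This tends to zero. Indeed, it is $O(t_*^{(\ta-\beta)/(\ta-\vr)})$ when $\ta>0$, while $\La=O(t_*^{-1}\log t_*)$ when $\ta=0$. Thus the left side is at most $C\de D(t)$ for $|v|^{-\beta}\le\de$ and large $t$.

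Finally, $mw|g(\tau)-e^{-\nu\tau}g_0\circ\Phi_{-\tau}|\le C_\tau\nu$. By Lemma \ref{term}(b) and the fact that $\nu\to0$ at infinity, $\sup_v\nu e^{-\nu t_*}/w=o(D(t))$. Hence
\[
\limsup_{t\to\infty}D(t)^{-1}\|g(t)-e^{-\nu t}g_0\circ\Phi_{-t}\|_m\le C\de,
\]
and $\de$ is arbitrarily small.
\end{proof}

\subsection{Large Gaussian tails}
\begin{proof}[The proof of Theorem \ref{th2}, part {\rm(iv)}]
Put $\fm=e^{(a+q/4)|v|^2}\sim mw$ and
\[
g_0=(I-\Pi)\big(A\fm^{-1}\mathbf 1_{|v|\ge N}\big),
\]
where $A$ is fixed below and $N\to\infty$. The projection of $A\fm^{-1}\mathbf 1_{|v|\ge N}$ is $O(Ae^{-cN^2}\jb v^2\mu)$. So for large $N$ we have $F_0\ge0$, $\|g_0\|_\fm\le2A$, and $\fm F_0\ge A/2$ for $|v|\ge N$. Moreover $\|g_0\|_1+\|g_0\|_{(6)}\to0$. By Proposition \ref{small} with the weight $\jb v^6$, the solution is global and $\nu[F]\le2\nu$. For $r\ge N$ set
\[
y(r)=\operatorname*{ess\,inf}\big\{\fm F(t,x,v):\ x\in\Om,\ |v|\ge r,\ 1\le t|v|^\vr\le8\big\}.
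\]
On this set all damping factors are bounded below, so $y(N)\ge cA$. Here and below $c$ is independent of $A$ and $N$.

Let $|v|\ge2r$ and $1\le t|v|^\vr\le8$. In the gain term of Duhamel's formula keep only
\[
0.9^{|\vr|}\le s|v|^\vr\le1,\qquad|u|\le1,\qquad|\phi-\pi/4|\le0.1 .
\]
For large $N$, both $|u'|$ and $|v'|$ then lie in $[|v|/2,\,0.9|v|]$. Hence $s|u'|^\vr$ and $s|v'|^\vr$ lie in $[1,8]$. Also $\fm(v)/(\fm(u')\fm(v'))=1/\fm(u)\ge c$. The retained time interval has length $c|v|^{-\vr}$, and the integral of $B$ over the retained $(u,\omega)$ is at least $c|v|^\vr$. Therefore
\[
y(2r)\ge c\,y(r)^2 .
\]
If $A>2c^{-2}$, then $y(2^jN)\to\infty$ as $j\to\infty$. Since $\fm\mu$ is bounded, $\sup_t\|g(t)\|_\fm=\infty$.
\end{proof}

\subsection{Polynomial tails in the energy norm}
\begin{proof}[The proof of \eqref{poly} and of the reverse inequality]
Use the linear case of Proposition \ref{small} with $m=\jb v^6$ and $W\sim\jb v^p$, for arbitrary $p$. It shows that $S(t)-\Pi$, as a map from $\|\cdot\|_{m_0}$ to $\|\cdot\|_\CE$, decays faster than every power of $t$. Since $l<5$ in \eqref{S0}, it follows from \eqref{S0E} and \eqref{split} that
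\begin{equation}\label{linE}
\|(S(t)-\Pi)h\|_\CE\le C_j(1+t)^{-(j-5)/|\vr|}\|h\|_{(j)}\qquad\text{for every }j>5 .
\end{equation}

Let $k_0=(k+5)/2$ and $\sigma=(k-5)/|\vr|$. Part (i), with $m=\jb v^{k_0}$ and $w=\jb v^{k-k_0}$, gives a global solution with
\[
\|g(t)\|_{(k)}\le C,\qquad\|g(t)\|_{(k_0)}^2\le C(1+t)^{-\sigma}.
\]
By \eqref{Q}, $\|Q(g,g)\|_{(j+|\vr|)}\le C\|g\|_{(j)}^2$, and $\Pi Q(g,g)=0$. In Duhamel's formula use this with $j=k$ for $s\le t/2$, and with $j=k_0$ for $s\ge t/2$. Then \eqref{linE} gives
\begin{align*}
\|g(t)\|_\CE\le{}&C(1+t)^{-\sigma}+C\int_0^{t/2}(1+t-s)^{-1-\sigma}ds\\
&+C\int_{t/2}^t(1+t-s)^{-1-\sigma/2}(1+s)^{-\sigma}ds\le C(1+t)^{-\sigma}.
\end{align*}

Suppose finally that $F_0\ge c\jb v^{-k}$ for large $|v|$. We have $\nu[F]\le C\nu$. Dropping the gain term shows that $F(t)\ge c'\jb v^{-k}$ for $|v|\ge t^{1/|\vr|}$ and large $t$. The Maxwellian is negligible on this region. Integrating $\jb v^2(F-\mu)$ over it gives $\|g(t)\|_\CE\ge c''t^{-\sigma}$. This completes the proof of Theorem \ref{th2}, and hence of Theorem \ref{th1}.
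\end{proof}

\end{document}
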